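\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\begin{document}

\title[Minimal control time for the Kuramoto--Sivashinsky equation]{The Kuramoto--Sivashinsky equation is not globally controllable in small time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear Kuramoto--Sivashinsky equation is not globally null-controllable in small time by boundary or localized controls. This holds on every interval and network, for every value of the anti-diffusion parameter, and with no restriction on the number or the size of the controls. Any two states which differ in the uncontrolled region are separated by a positive minimal time, and the states reachable from a given one, in arbitrary time, form a nowhere dense set. On a star-shaped tree with non-critical parameter, the minimal null-control time of a state of amplitude $\eps$ has exact order $(\log(1/\eps))^{-3}$. The main tool is a Harnack inequality for the primitive of the solution, which holds although the equation has no maximum principle.
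\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the global controllability of the nonlinear Kuramoto--Sivashinsky (KS) equation
\begin{equation}\label{KS}
y_t+y_{xxxx}+\mu y_{xxx}+\lambda y_{xx}+yy_x=0
\end{equation}
on a network $\Gamma$ with finitely many bounded edges. An interval and a circle are particular cases. The real numbers $\lambda$ and $\mu$ are fixed. The classical equation corresponds to $\lambda>0$ and $\mu=0$, and $\mu\neq0$ gives its dispersive version.

Our model problem is posed on the star with $N\geq2$ edges of length $L$. For $i,j\in\{1,\dots,N\}$ it reads
\begin{equation}\label{star}
\left\{\begin{array}{ll}
y^i_t+y^i_{xxxx}+\lambda y^i_{xx}+y^iy^i_x=0, & (t,x)\in(0,T)\times(0,L),\\[4pt]
y^i(t,0)=y^j(t,0),\quad y^i_{xx}(t,0)=y^j_{xx}(t,0), & t\in(0,T),\\[4pt]
\sum_{i} y^i_x(t,0)=\sum_{i} y^i_{xxx}(t,0)=0, & t\in(0,T),\\[4pt]
y^i(t,L)=0,\quad y^i_x(t,L)=f^i(t), & t\in(0,T),\\[4pt]
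y^i(0,x)=y_0^i(x), & x\in(0,L),
\end{array}\right.
\end{equation}
where the $f^i$ are the controls. Cazacu, Ignat and Pazoto \cite{CIP} proved that the linear part of \eqref{star} is null-controllable in any time, with $N-1$ controls, if $\lambda>0$ lies outside
\[
\mathcal N:=\Big\{\frac{\pi^2(m^2+n^2)}{4L^2}:\ m,n\in\mathbb N,\ 1\leq m<n,\ m\equiv n \bmod 2\Big\}.
\]
Their motivation was the nonlinear equation, for which the corresponding question is the following.

\smallskip
\emph{Can every initial state of \eqref{KS} be steered to zero in every time $T>0$ by controls which act at the vertices, or on a proper part of $\Gamma$? If not, how much time is needed?}
\smallskip

Equation \eqref{KS} models phase turbulence \cite{KT} and the instability of flame fronts \cite{Siv}. Its linear control theory on an interval is due to Cerpa \cite{Cer} and to Cerpa, Guzm\'an and Mercado \cite{CGM}. Local controllability of the nonlinear equation was proved by Cerpa and Mercado \cite{CM} and by Takahashi \cite{Tak}; see also \cite{HM}. In these nonlinear results the admissible size of the data depends on $T$. The small-time global results known to us use forces spread over the whole domain. Gao supplemented the boundary controls with a force which is constant in space \cite{Gao1}, as Chapouly had done for the Burgers equation \cite{Cha}. He also treated forcing by finitely many Fourier modes \cite{Gao2}. Majumdar and Mondal \cite{MM} use bilinear controls. As far as we know, the question above was open even on an interval with all four boundary values as controls.

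For the viscous Burgers equation the answer is negative. Obstructions to approximate controllability can be found in \cite{FI}. Fern\'andez-Cara and Guerrero \cite{FG} obtained sharp estimates of the minimal null-control time for small data. Guerrero and Imanuvilov \cite{GI} showed that small-time global null-controllability fails even with controls at both ends. The last two works rely on the comparison principle or on the Hopf--Cole transformation. Neither tool exists for \eqref{KS}. We show that the answer is nevertheless negative.

To state the results, fix a bounded open interval $I$. A \emph{local solution} is a real function $y\in C([0,T];L^2_{\rm loc}(I))$ which satisfies \eqref{KS} in $\mathcal D'((0,T)\times I)$, with $yy_x=(y^2/2)_x$. When $I$ is part of an edge of $\Gamma$, a \emph{trajectory} is any $y\in C([0,T];L^2(\Gamma))$ whose restriction to $I$ is a local solution. Nothing is required outside $I$. Thus all coupling conditions, all boundary controls and all distributed controls vanishing on $I$ are allowed.

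\begin{theorem}[Obstructions to global controllability]\label{T1}
Let $\lambda,\mu\in\mathbb R$ and $y_0,y_1,\varphi\in L^2(\Gamma)$.
\begin{enumerate}
\item If $y_0\neq y_1$ in $L^2(I)$, there are $T_*,\eta>0$ such that every trajectory with $T\leq T_*$ satisfies
\[
\|y(0)-y_0\|_{L^2(I)}+\|y(T)-y_1\|_{L^2(I)}\geq\eta .
\]
\item Suppose that $y_n(T_n)\to y_1$ in $L^2(\Gamma)$, for some trajectories with $y_n(0)=y_0$ and arbitrary times $T_n>0$. Then $y_1=y_0$ on $I$ or $y_1\in C^\infty(I)$. In particular, the states reachable from $y_0$ in arbitrary time form a nowhere dense subset of $L^2(\Gamma)$.
\item If $\varphi\neq0$ in $L^2(I)$, there is $c>0$ such that, for all small $\eps>0$, every trajectory from $\eps\varphi$ to $0$ has
$T\geq c\,(\log(1/\eps))^{-3}$.
\end{enumerate}
\end{theorem}

The last bound is sharp. Set $X_T:=C([0,T];L^2(\Gamma))\cap L^2(0,T;H^2(\Gamma))$, where the spaces on $\Gamma$ are products over the edges. Let $T_{\min}(y_0)$ be the infimum of the times $T$ for which \eqref{star} has a solution $y\in X_T$, with $f\in H^1(0,T)^N$, such that $y(T)=0$.

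\begin{theorem}[Minimal time for model \eqref{star}]\label{T2}
Let $\lambda>0$, $\lambda\notin\mathcal N$ and $\varphi\in L^2(\Gamma)\setminus\{0\}$. There are $c,C>0$ such that, for all small $\eps>0$,
\[
\frac{c}{(\log(1/\eps))^{3}}\leq T_{\min}(\eps\varphi)\leq\frac{C}{(\log(1/\eps))^{3}} .
\]
The upper bound is achieved with $f^N\equiv0$.
\end{theorem}

Theorem \ref{T1} follows from two interior estimates. A \emph{potential} of a local solution $y$ is a function $h$ such that
\begin{equation}\label{pot}
h_x=y,\qquad h_t+\tfrac12h_x^2+h_{xxxx}+\mu h_{xxx}+\lambda h_{xx}=0 .
\end{equation}
By \eqref{KS}, potentials exist and are unique up to a constant. They are smooth on $(0,T]\times I$ by Lemma \ref{reg} below. Every primitive of $y(T)$ is the final value of a potential.

\begin{theorem}[Harnack inequality]\label{T3}
Let $J\subset I$ be a compact interval. Let $h$ be a potential of a local solution, with $h(T,\cdot)\geq0$ on $I$. Then
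\[
\max_J h(T,\cdot)\leq CM,\qquad\text{where}\quad M:=\min_J h(T,\cdot)+1+\frac1T .
\]
Moreover, $|h|\leq CM$ and $|\partial_x^ny|\leq C_nM^{(3+n)/2}$ on $[T-c/M,T]\times J$ for all $n\geq0$. The positive constants depend only on $\lambda,\mu,I,J$ and, for $C_n$, on $n$.
\end{theorem}

\begin{theorem}[Influence of the controls in small time]\label{T4}
Let $J\subset I$ be a compact interval and $R>0$. There are $\tau,c,C>0$, depending only on $\lambda,\mu,I,J,R$, with the following property. If $T\leq\tau$ and $y,z$ are local solutions whose initial and final states have norm at most $R$ in $L^2(I)$, then
\[
\sup_{0\leq t\leq T}\|y(t)-z(t)\|_{L^2(J)}\leq C\|y(0)-z(0)\|_{L^2(I)}+Ce^{-cT^{-1/3}} .
\]
\end{theorem}

\begin{remark}
Theorem \ref{T3} involves neither the initial state nor the boundary values. The solution $y=x/(t+T)$ shows that the term $1/T$ has the right order. In Theorem \ref{T4} no bound is assumed at intermediate times. Hence a fast control, however large, either leaves a large final state or has an exponentially small effect on $J$.
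\end{remark}

The difficulty is that a control may flood $I$ with a solution of arbitrarily large amplitude and then try to remove it. The localized energy identity contains the flux $y^3/3$, which the dissipation does not absorb. We proceed in three steps. First, local averages of $h$ obey an upper bound of Hopf--Lax type, without any a priori estimate. Second, a large potential obeys an approximate comparison principle from below, provided that its size is already known. Third, an induction on scales removes this proviso: a bound at level $4k$ and length $\delta/2$ implies a bound at level $k$ and length $\delta$, with the same constant.

The second step uses ideas from conservation laws. Panov \cite{Pan} and De Lellis, Otto and Westdickenberg \cite{DOW} showed that one convex entropy selects the entropy solution of the inviscid Burgers equation. The proof in \cite{DOW} goes through the viscosity solution property of the potential. Giacomelli and Otto \cite{GO} combined this fact with local $L^4$ estimates to bound periodic solutions of the KS equation. Lemmas \ref{energy} and \ref{comp} are local, quantitative variants of these ideas. The induction on scales is in the spirit of doubling arguments such as \cite{PQS}. The upper bound in Theorem \ref{T2} uses the spectral results of \cite{CIP} and standard methods. We do not study whether large data can be steered to zero in large time.

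Section \ref{S2} contains the proof of Theorem \ref{T3}. Theorems \ref{T4} and \ref{T1} are proved in Section \ref{S3}, and Theorem \ref{T2} in Section \ref{S4}. Section \ref{S5} gives two consequences which are uniform in the initial state.

\section{The KS equation without boundary conditions}\label{S2}

All constants may depend on $\lambda$ and $\mu$. We write
\[
I_d:=\{x\in I:\operatorname{dist}(x,\partial I)>d\}.
\]
In this section $a,b$ denote real numbers with $|a|\leq|\mu|$ and $|b|\leq|\lambda|$.

\subsection{Interior regularity}

\begin{lemma}\label{reg}
Let $v$ solve $v_t+v_{xxxx}+av_{xxx}+bv_{xx}+(v^2/2)_x=0$ in the sense of distributions in $(-1,0)\times(-1,1)$, and let its $L^2$ norm there be at most $A$. Then $v$ is smooth on $[-\frac12,0]\times[-\frac12,\frac12]$. On this set $v$ and its derivatives are bounded in terms of $A$ and of their order.
\end{lemma}

\begin{proof}
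The fundamental solution $G$ of the linear part $\mathcal L$ vanishes for $t<0$ and is smooth away from the origin. It satisfies the classical bounds \cite{Eid}
\[
|\partial_x^jG(t,x)|\leq C_jt^{-(1+j)/4}\exp\big(-c(x^4/t)^{1/3}\big),\qquad 0<t\leq1 .
\]
Let $E=\chi G$, where the cutoff $\chi$ has small support and equals $1$ near the origin. Then $\mathcal LE$ is the Dirac mass plus a function $S\in C_c^\infty$. Moreover, $E_x\in L^p$ for $1\leq p<5/2$, and $E_{xx}\in L^1$. Both $E$ and $S$ are supported in $\{t\geq0\}$. Therefore
\[
v=-\tfrac12E_x*v^2-S*v
\]
in a slightly smaller rectangle with the same top. We use Young's inequality with $p=12/5$, $12/5$ and $2$, shrinking the rectangle each time. This bounds $v$ in $L^{12/5}$, then in $L^4$, and then in $L^\infty$. The formula
$\partial_x^{j+1}v=-\frac12E_{xx}*\partial_x^j(v^2)-(\partial_x^{j+1}S)*v$
bounds the space derivatives by induction. The equation gives the time derivatives.
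\end{proof}

For $0<r\leq1$, the function $r^3y(t_0+r^4t,x_0+rx)$ solves the equation of Lemma \ref{reg} with $a=\mu r$ and $b=\lambda r^2$. Hence local solutions are smooth on $(0,T]\times I$.

\subsection{Averages of the potential}

Let $\rho(z)$ be the multiple of $(1-z^2)_+^8$ with integral $1$. Note that $|\rho^{(j)}|^2\leq C\rho$ for $j\leq3$. We set
\[
[g]_r(t,x):=\int g(t,x+rz)\rho(z)\dd z .
\]
In the next two lemmas $h$ is a potential of an arbitrary local solution $y$.

\begin{lemma}\label{sub}
There is a constant $C_0$ such that
\begin{equation}\label{HL}
[h]_r(t,x)\leq[h]_r(s,x')+C_0\Big(\frac{|x-x'|^2}{t-s}+\frac1{r^2}\Big)
\end{equation}
whenever $0<r\leq d\leq1$, $x,x'\in I_d$, $0<s<t\leq T$ and $t-s\leq d^4$.
\end{lemma}

\begin{proof}
Let $\xi(\theta)$ and $\ell(\theta)\in(0,1]$ be Lipschitz functions of time, with $\xi(\theta)\in I_{\ell(\theta)}$. By \eqref{pot} and integration by parts,
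\begin{equation}\label{avg}
\frac{\mathrm d}{\mathrm d\theta}[h]_\ell(\theta,\xi)=-\frac12[y^2]_\ell(\theta,\xi)+\int y(\theta,\xi+\ell z)g(z)\dd z,
\end{equation}
where $g=(\xi'+\ell'z)\rho+\ell^{-3}\rho'''-\mu\ell^{-2}\rho''+\lambda\ell^{-1}\rho'$. Since $|yg|\leq y^2\rho/4+g^2/\rho$ on $(-1,1)$, we obtain
\begin{equation}\label{avg2}
\frac{\mathrm d}{\mathrm d\theta}[h]_\ell(\theta,\xi)+\frac14[y^2]_\ell(\theta,\xi)\leq C\big(|\xi'|^2+|\ell'|^2+\ell^{-6}\big).
\end{equation}
Let $\xi$ be affine with $\xi(s)=x'$ and $\xi(t)=x$. Put
\[
\ell=\min\{d,(r^4+\vartheta)^{1/4}\},\qquad\vartheta=\min\{\theta-s,t-\theta\}.
\]
Then $\ell(s)=\ell(t)=r$ and $|\ell'|^2+\ell^{-6}\leq d^{-6}+2(r^4+\vartheta)^{-3/2}$. The integral of the last expression over $(s,t)$ is at most $d^{-2}+8r^{-2}\leq9r^{-2}$. Integrating \eqref{avg2} gives \eqref{HL}.
\end{proof}

\begin{lemma}\label{point}
Let $0<r\leq1$, $r^4<t\leq T$ and $x\in I_{2r}$. If $|[h]_r|\leq Ar^{-2}$ on $[t-r^4,t]\times[x-r,x+r]$, then
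\[
|\partial_x^nh(t,x)|\leq C(A,n)\,r^{-2-n},\qquad n\geq0 .
\]
\end{lemma}

\begin{proof}
Let $|x'-x|\leq r$ and integrate \eqref{avg2} with $\xi\equiv x'$ and $\ell\equiv r$. Since $\rho\geq c$ on $[-\frac12,\frac12]$, we get
\[
\int_{t-r^4}^t\int_{x'-r/2}^{x'+r/2}y^2\leq\frac{C(1+A)}r .
\]
Thus the square of the $L^2$ norm of $(r/2)^3y(t+(r/2)^4\theta,x'+rz/2)$ on $(-1,0)\times(-1,1)$ is at most $C(1+A)$. Lemma \ref{reg} gives $|\partial_x^ny(t,x')|\leq C(A,n)r^{-3-n}$. This proves the claim for $n\geq1$. It also gives $|h(t,x)-[h]_r(t,x)|\leq C(A)r^{-2}$, which settles $n=0$.
\end{proof}

\subsection{Qualitative properties of large solutions}

Given a level $k>0$ and a length $0<\delta\leq1$, put
\begin{equation}\label{scale}
\sigma=\frac{\delta^2}k,\qquad\nu=\frac1{k\delta^2},\qquad u(t,x)=\frac1k\,h(t_0+\sigma t,x_0+\delta x).
\end{equation}
With $a=\mu\delta$ and $b=\lambda\delta^2$, equation \eqref{pot} becomes
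\begin{equation}\label{visc}
u_t+\tfrac12v^2+\nu w_x=0,\qquad v:=u_x,\quad w:=v_{xx}+av_x+bv .
\end{equation}

We shall use one identity twice. Let $\Phi(t,x,u)$ be of class $C^2$. We evaluate $\Phi$ and its partial derivatives at $u=u(t,x)$, and assume that the resulting functions have compact support in $x$. Let $D$ denote the total derivative in $x$. For $\theta\in\{0,1\}$,
\begin{equation}\label{id}
\begin{split}
\ddt\int\Phi\Big(\theta+\frac{v^2}2\Big)\dd x
={}&\int\Big\{\Phi_t\Big(\theta+\frac{v^2}2\Big)+\Phi_x\frac{v^3}3+\Phi_u\Big(\frac{v^4}{12}-\theta\frac{v^2}2\Big)\Big\}\dd x\\
&-\nu\int\Big\{D^2(\Phi v)-D\Big(\Phi_u\Big(\theta+\frac{v^2}2\Big)\Big)\Big\}w\dd x .
\end{split}
\end{equation}
This follows from \eqref{visc}, from $v_t=-vv_x-\nu w_{xx}$, and from
$-\int\Phi v^2v_x=\int(\Phi_x+\Phi_uv)v^3/3$.

Fix $\kappa=1/64$ and $Q=[-2\kappa,0]\times[-2\kappa,2\kappa]$.

\begin{lemma}\label{energy}
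Let $H\geq1$ and $0<\nu\leq1$. If $u$ is a smooth solution of \eqref{visc} with $|u|\leq H$ in $Q$, then
\[
\sup_{-\kappa\leq t\leq0}\int_{-\kappa}^\kappa v^2\dd x+\nu\int_{-\kappa}^0\int_{-\kappa}^\kappa v_{xx}^2\dd x\dd t\leq C(H).
\]
\end{lemma}

\begin{proof}
Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $[-\kappa,0]\times[-\kappa,\kappa]$, and zero near the bottom and the sides of $Q$. At each time set
\[
X_1=\zeta v,\qquad X_2=\zeta^2v_x,\qquad X_3=\zeta^3v_{xx},
\]
and $A_1=\int X_1^6$, $A_2=\int|X_2|^3$, $A_3=\int X_3^2$. Constants in this proof may depend on $H$. Integration by parts gives
\[
A_1=-\int u\,(\zeta^6v^5)_x\leq C\int\big(X_1^4|X_2|+|X_1|^5\big),
\]
so $A_1\leq C(1+A_2)$ by Young's inequality. Similarly,
\begin{align*}
A_2=-\int v\,(\zeta^6|v_x|v_x)_x&\leq C\int\big(|X_1X_2X_3|+|X_1|X_2^2\big)\\
&\leq C(1+A_2)^{1/2}A_3^{1/2}+C(1+A_2)^{5/6}.
\end{align*}
Consequently,
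\begin{equation}\label{GN}
A_1+A_2\leq C(1+A_3).
\end{equation}

We use \eqref{id} with $\theta=0$ and $\Phi=\psi F$, where $\psi=\zeta^6$, $F=1-\eta u$ and $0<\eta\leq1/(2H)$. Thus $\frac12\leq F\leq\frac32$. The second expression in braces in \eqref{id} equals
\[
\psi Fv_{xx}-2\eta\psi vv_x+2\psi_xFv_x-\tfrac32\eta\psi_xv^2+\psi_{xx}Fv .
\]
Its product with $w$ is
\begin{multline*}
\big(FX_3-2\eta X_1X_2+O(|X_1|+X_1^2+|X_2|)\big)\big(X_3+O(|X_1|+|X_2|)\big)\\
\geq\tfrac14X_3^2-C\eta^2X_1^2X_2^2-C(X_1^2+X_1^4+X_2^2),
\end{multline*}
with $C$ independent of $\eta$. By H\"older's inequality and \eqref{GN}, the integral of the right side is at least
\[
\tfrac14A_3-C\eta^2(1+A_3)-C(1+A_3)^{2/3}.
\]
We fix $\eta=\eta(H)$ so small that this is at least $A_3/8-C$.

The first expression in braces in \eqref{id} is at most
$C\zeta^5(v^2+|v|^3)-\eta\zeta^6v^4/12$. This is bounded above, because $\zeta^5|v|^j\leq(\zeta^6v^4)^{j/4}$ for $j=2,3$. Hence
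\[
\ddt\int\psi F\frac{v^2}2\dd x+\frac\nu8A_3\leq C,
\]
and we integrate from $t=-2\kappa$.
\end{proof}

The next lemma replaces the comparison principle.

\begin{lemma}\label{comp}
For $H\geq1$ and $\gamma>0$ there is $\nu_1(H,\gamma)\in(0,1]$ with the following property. Let $u$ be as in Lemma \ref{energy}, with $\nu\leq\nu_1$. Let $s\in[-\kappa,0)$, and let $\beta$ be a smooth function on $[s,0]\times[-\kappa,\kappa]$ such that
\[
\beta_t\leq-\tfrac32,\qquad|\beta_x|\leq\tfrac12,\qquad|\beta|+|\beta_{xx}|\leq6 .
\]
If $u>\beta$ on the bottom and the sides of this rectangle, then $u(0,0)>\beta(0,0)-\gamma$.
\end{lemma}

\begin{proof}
Use \eqref{id} on $(-\kappa,\kappa)$ with $\theta=1$ and $\Phi=(\beta-u)_+^4$. This function vanishes near the sides and at $t=s$. We have $\Phi_u\leq0$, $\Phi_t=-\beta_t\Phi_u$ and $\Phi_x=-\beta_x\Phi_u$. The first expression in braces is therefore $\Phi_u$ times
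\[
-\beta_t\Big(1+\frac{v^2}2\Big)-\beta_x\frac{v^3}3+\frac{v^4}{12}-\frac{v^2}2\geq\frac{v^2}{12}\big(3-2|v|+v^2\big)\geq0 ,
\]
so it is nonpositive. The second one is $\Phi v_{xx}+g$, where
\[
|g|\leq C\big(1+|v|^3+(1+|v|)|v_x|\big).
\]

Put $Z(t)=1+\|v_{xx}(t)\|_2$, with norms taken on $(-\kappa,\kappa)$. By Lemma \ref{energy}, $\|v\|_2\leq C$ and $\nu\int_s^0Z^2\leq C$. Interpolation gives $\|v\|_\infty\leq CZ^{1/4}$ and $\|v_x\|_2\leq CZ^{1/2}$. Hence $\|g\|_2\leq CZ^{3/4}$ and $\|w-v_{xx}\|_2\leq CZ^{1/2}$. Dropping the term $-\nu\int\Phi v_{xx}^2\leq0$, we obtain
\begin{equation}\label{smallE}
\int_{-\kappa}^\kappa(\beta-u)_+^4(0,x)\dd x\leq C\nu\int_s^0Z^{7/4}\dd t\leq C(H)\nu^{1/8}.
\end{equation}
The function $(\beta-u)(0,\cdot)$ is $\frac12$-H\"older with constant $C(H)$. If its value at $x=0$ were at least $\gamma$, the left side of \eqref{smallE} would be at least $c(H,\gamma)>0$. This is impossible for small $\nu$.
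\end{proof}

\subsection{Induction on scales}

With the constants of Lemmas \ref{sub} and \ref{point}, define
\begin{equation}\label{H0}
A_0:=4+C_0(4\cdot22^2+1),\qquad H_0:=\max\{1,C(A_0,0)\}.
\end{equation}
The constant $\nu_0$ below is chosen after $H_0$.

\begin{proposition}\label{main}
There is $\nu_0>0$, depending only on $\lambda$ and $\mu$, with the following property. Let $0<d\leq1$ and $T\leq d^4$, and let $h$ be a potential with $h(T,\cdot)\geq0$ on $I$. Call $(t_0,x_0,k,\delta)$ \emph{admissible} if $0<\delta\leq d$, $k\delta^2\geq1/\nu_0$, $h(t_0,x_0)\leq k$ and, with $\sigma=\delta^2/k$,
\[
\mathcal S:=[t_0-\tfrac{10}9\sigma,t_0]\times[x_0-40\delta,x_0+40\delta]\subset(0,T]\times I_d .
\]
Then every admissible quadruple satisfies
\begin{enumerate}
\item[(a)] $|h|\leq H_0k$ on $[t_0-\sigma/2,t_0]\times[x_0-\delta,x_0+\delta]$;
\item[(b)] $h(t_0-\sigma,x')\leq3k$ for some $x'$ with $|x'-x_0|\leq20\delta$.
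\end{enumerate}
\end{proposition}

\begin{proof}
The \emph{successors} of an admissible quadruple are the quadruples $(t,x,4k,\delta/2)$ with
\[
t_0-\sigma\leq t\leq t_0,\qquad|x-x_0|\leq20\delta,\qquad h(t,x)\leq4k .
\]
They have the same value of $k\delta^2$, and their time scale is $\sigma/16$. Since $1+\frac{10}{9\cdot16}<\frac{10}9$, their rectangles lie in $\mathcal S$. So they are admissible. We prove the following claim, for $\nu_0$ small in terms of $H_0$.

\smallskip
\emph{If all successors of an admissible quadruple satisfy {\rm(a)}, then the quadruple itself satisfies {\rm(a)} and {\rm(b)}.}
\smallskip

Define $u$ and $\nu\leq\nu_0$ by \eqref{scale}, and let $\mathcal R=[-1,0]\times[-20,20]$. For $0<r\leq1$ and points of $\mathcal R$ with $s<t$, Lemma \ref{sub} gives
\begin{equation}\label{HLs}
[u]_r(t,x)\leq[u]_r(s,x')+C_0\Big(\frac{|x-x'|^2}{t-s}+\frac\nu{r^2}\Big).
\end{equation}
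The same lemma, used up to the final time where $h\geq0$, gives
\begin{equation}\label{low}
[u]_r\geq-C_0\nu r^{-2}\quad\text{on }\mathcal R .
\end{equation}

\smallskip\noindent\textit{Step 1: $u>-1$ on $\mathcal R$.}
Let $(t,x)\in\mathcal R$ with $u(t,x)\leq4$. This point defines a successor. Hence $|u|\leq4H_0$ on $[t-\frac1{32},t]\times[x-\frac12,x+\frac12]$, a set which contains $(t,x)+Q$. By Lemma \ref{energy},
\begin{equation}\label{hol}
|u(t,x)-[u]_r(t,x)|\leq C(H_0)r^{1/2},\qquad0<r\leq\kappa .
\end{equation}
Take $r=\nu^{1/4}$ in \eqref{low} and \eqref{hol}. If $\nu_0$ is small, we find
\[
u(t,x)\geq-C_0\nu^{1/2}-C(H_0)\nu^{1/8}>-1 .
\]

\smallskip\noindent\textit{Step 2: proof of {\rm(b)}.}
Suppose that $u(-1,x)>3$ for all $|x|\leq20$. Set
\[
B(t,x)=1-\frac74t-\frac{x^2}{100}.
\]
We have $B\leq11/4$ on $\mathcal R$ and $u(0,0)\leq B(0,0)$. Thus there is a first time $t_1\in(-1,0]$ at which $u(t_1,x_1)=B(t_1,x_1)$ for some $|x_1|\leq20$. In particular, $u\geq B$ on $\mathcal R\cap\{t\leq t_1\}$. Step 1 gives $x_1^2<375$, so $|x_1|+\kappa<20$. Since $u(t_1,x_1)\leq4$, we also have $|u|\leq4H_0$ on $(t_1,x_1)+Q$.

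We apply Lemma \ref{comp} to $u(t_1+\cdot,x_1+\cdot)$, with $H=4H_0$, $\gamma=\kappa^2/2$, $s=\max\{-\kappa,-1-t_1\}$ and
\[
\beta(t,x)=B(t_1+t,x_1+x)+\gamma+\frac t4-x^2 .
\]
Here $\beta_t=-\frac32$, $|\beta_x|\leq\frac25+2\kappa<\frac12$, $|\beta|\leq3$ and $|\beta_{xx}|\leq3$. If $|x|=\kappa$ or $t=-\kappa$, then $\beta(t,x)<B(t_1+t,x_1+x)\leq u(t_1+t,x_1+x)$. If $t=-1-t_1$, then $\beta(t,x)<3<u(-1,x_1+x)$. For $\nu_0\leq\nu_1(4H_0,\gamma)$ the lemma yields $u(t_1,x_1)>B(t_1,x_1)$, a contradiction.

\smallskip\noindent\textit{Step 3: proof of {\rm(a)}.}
By Step 2, $u(-1,x')\leq3$ for some $|x'|\leq20$. Now take $r=\nu^{1/2}$. For small $\nu_0$, \eqref{hol} gives $[u]_r(-1,x')\leq4$. Then \eqref{HLs} and \eqref{low} imply
\[
|[u]_r|\leq A_0\quad\text{on }[-\tfrac34,0]\times[-2,2].
\]
In the original variables the radius of the average is $\tilde r=\delta r=k^{-1/2}$, and the bound reads $|[h]_{\tilde r}|\leq A_0\tilde r^{-2}$. Also $\tilde r\leq\delta$ and $\tilde r^4=\nu\sigma\leq\sigma/4$. Lemma \ref{point} applies at every point of the rectangle in (a), and gives $|h|\leq C(A_0,0)k\leq H_0k$ there. The claim is proved.

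\smallskip\noindent\textit{Step 4: conclusion.}
Suppose that an admissible quadruple violates (a). By the claim, so does one of its successors, and so on. For every $j$ we obtain a point of the first rectangle $\mathcal S$ where $|h|>4^jH_0k$. This is impossible, since $h$ is continuous on the compact set $\mathcal S$. Hence (a) always holds, and the claim then gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Choose $d\leq1$ with $J\subset I_{3d}$. We work on the last time interval of length $T'=\min\{T,d^4\}$. Set
\[
\delta=\frac d{40},\qquad k_0=\frac1{\nu_0\delta^2}+\frac{2\delta^2}{T'}\leq C\Big(1+\frac1T\Big).
\]
If $x_0\in I_{2d}$ and $k\geq\max\{k_0,h(T,x_0)\}$, the quadruple $(T,x_0,k,\delta)$ is admissible. By (a),
\[
h(T,x)\leq H_0\max\{k_0,h(T,x_0)\}\qquad\text{for }|x-x_0|\leq\delta .
\]
We start from a minimum point of $h(T,\cdot)$ on $J$ and iterate at most $1+|I|/\delta$ times. This gives $h(T,\cdot)\leq C'M$ on $I_{2d}$, and we may assume that $C'M\geq k_0$. Using (a) once more, with $k=C'M$, we get
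\[
|h|\leq CM\quad\text{on }[T-2c/M,T]\times I_{2d}.
\]
Since $M\geq1$, Lemma \ref{point} applies on $[T-c/M,T]\times J$ with $r$ a small fixed multiple of $M^{-1/2}$. It gives the bounds on $\partial_x^ny$. \qed

\section{The KS equation in small time}\label{S3}

\subsection{Preliminaries}

Let $P=\partial_x^4+\mu\partial_x^3+\lambda\partial_x^2$. For a smooth weight $m\geq0$ with compact support put
\[
W[m]:=m+\frac{m_x^2+m_{xx}^2}m+|m_{xxx}|+|m_{xxxx}| ,
\]
where the quotient is set to zero on $\{m=0\}$. This function is bounded for the weights used below. For smooth $w$, integration by parts gives
\begin{align*}
\int mww_{xxxx}&=\int mw_{xx}^2+2\int m_{xx}ww_{xx}-\frac12\int m_{xxxx}w^2,\\
\int mww_{xxx}&=-\frac32\int m_xww_{xx}+\frac14\int m_{xxx}w^2,\\
\int mw_x^2&=-\int mww_{xx}+\frac12\int m_{xx}w^2 .
\end{align*}
By Young's inequality, there is $C=C(\lambda,\mu)$ such that
\begin{equation}\label{gard}
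\int mwPw\geq\int mw_x^2-C\int W[m]w^2 .
\end{equation}

\subsection{Bounds up to the initial time}

\begin{proposition}\label{apriori}
Let $J\subset I$ be a compact interval and $R>0$. There are $\tau,C>0$ such that every local solution with $T\leq\tau$, $\|y(0)\|_{L^2(I)}\leq R$ and $\|y(T)\|_{L^2(I)}\leq R$ satisfies
\[
\sup_{0\leq t\leq T}\|y(t)\|_{L^2(J)}^2+\int_0^T\|y(t)\|_{H^1(J)}^2\dd t\leq C .
\]
\end{proposition}

\begin{proof}
Choose $d\leq1$ with $J\subset I_{5d}$, and let $\tau\leq d^4$. The constants $C$ below depend only on $\lambda,\mu,I,d,R$. Normalize the potential by $\inf_Ih(T,\cdot)=0$, so that $0\leq h(T,\cdot)\leq|I|^{1/2}R$. By \eqref{avg}, with constant $\xi$ and $\ell$, and by the continuity of $y$ in $L^2_{\rm loc}$, the function $h$ extends continuously to $[0,T]\times I$. Put
\[
K:=\sup_Ih(0,\cdot).
\]
The oscillation of $h(0,\cdot)$ is at most $|I|^{1/2}R$, but we have as yet no bound on $K$. Define $\Lambda>0$ by $\frac89\Lambda^2=1/\nu_0$, and set
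\[
t_*:=\max\{t\in(0,T]:K\leq6\Lambda t^{-1/2}\}.
\]

\smallskip\noindent\textit{Step 1: the estimate holds on $[0,t_*]$.}
Lemma \ref{sub}, used from the initial time and up to the final time, gives
\[
-C_0r^{-2}\leq[h]_r\leq K+C_0r^{-2}\quad\text{on }(0,T]\times I_d,\qquad0<r\leq d .
\]
For $t\leq t_*$ take $r=(t/2)^{1/4}$. Then $K\leq6\Lambda r^{-2}$, and Lemma \ref{point} yields
\begin{equation}\label{crit}
|y(t,x)|\leq Ct^{-3/4},\qquad0<t\leq t_*,\quad x\in I_{2d}.
\end{equation}
Let $\zeta\in C_c^\infty(I_{2d})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $I_{3d}$. Put $m=\zeta^{48}$ and $e(t)=\int my^2$. We have $W[m]+|m_x|\leq C\zeta^{44}$ and
\[
e'=-2\int myPy+\frac23\int m_xy^3 .
\]
By \eqref{gard}, \eqref{crit} and H\"older's inequality,
\[
e'+2\int my_x^2\leq Ct^{-3/4}\int\zeta^{44}y^2\leq Ct^{-3/4}e^{11/12}\big(t^{-3/2}\big)^{1/12}\leq Ct^{-7/8}(1+e).
\]
Since $t^{-7/8}$ is integrable and $e(0)\leq R^2$, Gronwall's lemma gives
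\begin{equation}\label{early}
\sup_{0\leq t\leq t_*}\|y(t)\|_{L^2(I_{3d})}^2+\int_0^{t_*}\|y(t)\|_{H^1(I_{3d})}^2\dd t\leq C .
\end{equation}
By \eqref{avg} and \eqref{early}, both $\partial_t[h]_d$ and $h-[h]_d$ are bounded by $C$ on $(0,t_*]\times I_{4d}$. Hence there is a constant $C_1$, with the same dependence as $C$, such that
\begin{equation}\label{stay}
h\geq K-C_1\quad\text{on }[0,t_*]\times I_{4d}.
\end{equation}

\smallskip\noindent\textit{Step 2: $t_*=T$ if $\tau$ is small.}
Suppose that $t_*<T$. Then $K=6\Lambda t_*^{-1/2}>6\Lambda\tau^{-1/2}$. For $n\geq0$ set
\[
t_n=9^{-n}T,\qquad k_n=\Lambda t_n^{-1/2},\qquad\sigma_n=\tfrac89t_n,\qquad\delta_n=(k_n\sigma_n)^{1/2}.
\]
We have $k_n\delta_n^2=1/\nu_0$, $\frac{10}9\sigma_n<t_n$, $t_n-\sigma_n=t_{n+1}$ and $3k_n=k_{n+1}$. Moreover, $\sum\delta_n\leq CT^{1/4}$. We take $\tau$ so small that $20\sum\delta_n<d$ and $k_0\geq|I|^{1/2}R$.

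Start from any $x_0\in J$ and apply Proposition \ref{main}(b) to $(t_n,x_n,k_n,\delta_n)$ for $n=0,1,\dots$. We obtain points $x_n\in I_{4d}$ with
\[
|x_{n+1}-x_n|\leq20\delta_n,\qquad h(t_n,x_n)\leq k_n .
\]
Choose $n$ with $t_*/9<t_n\leq t_*$. By \eqref{stay},
\[
K-C_1\leq k_n<3\Lambda t_*^{-1/2}=K/2 .
\]
Thus $6\Lambda\tau^{-1/2}<K<2C_1$, which is false for small $\tau$. So $t_*=T$, and \eqref{early} is the desired estimate.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

Let $J'\subset I$ be a compact interval which contains $J$ in its interior. Take $\tau\leq1$ from Proposition \ref{apriori}, applied on $J'$. Put $w=y-z$ and $q=(y+z)/2$. Then $w_t+Pw+(qw)_x=0$, and
\begin{equation}\label{wq}
\sup_t\|w(t)\|_{L^2(J')}^2+\int_0^T\|q(t)\|_{L^\infty(J')}^2\dd t\leq C .
\end{equation}
For a weight $m(t,x)\geq0$ supported in $J'$ we have
\[
2\Big|\int qw(mw)_x\Big|\leq\int\frac{m_x^2}mw^2+\int mw_x^2+2\|q\|_{L^\infty(J')}^2\int mw^2 .
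\]
Together with \eqref{gard}, this gives
\begin{equation}\label{diff}
\ddt\int mw^2\leq\int\big(m_t+C_2W[m]\big)w^2+2\|q\|_{L^\infty(J')}^2\int mw^2 ,
\end{equation}
where $C_2=C_2(\lambda,\mu)$.

Choose smooth functions $\zeta,\omega:I\to[0,1]$ as follows. The function $\zeta$ is supported in $J'$ and equals $1$ near $J$. The function $\omega$ vanishes on $J$ and equals $1$ near the closure of $\{\zeta\neq1\}$. For $0<c_1\leq1$ set
\[
m=\zeta^4e^{-A\omega^4},\qquad A=c_1s^{-1/3},\qquad s=2T-t .
\]
Then $m_t=-A\omega^4m/(3s)\leq0$. Near every point of $I$, either $\omega\equiv1$ or $\zeta\equiv1$. In the first case $W[m]\leq Ce^{-A}$. In the second case put $\Theta=A\omega^3+A^{1/4}$. For $1\leq j\leq4$,
\[
|\partial_x^j(A\omega^4)|\leq CA\omega^{4-j}=C(A\omega^3)^{(4-j)/3}(A^{1/4})^{(4j-4)/3}\leq C\Theta^j .
\]
Hence $|\partial_x^jm|\leq C\Theta^jm$. Since $A^4=c_1^3A/s$, we get
\[
W[m]\leq C(1+\Theta^4)m\leq C\Big(1+A+c_1^3\frac{A\omega^4}s\Big)m,
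\]
with $C$ independent of $c_1$. We fix $c_1$ so small that $m_t$ absorbs $C_2$ times the last term. In both cases,
\[
m_t+C_2W[m]\leq C(1+A)m+Ce^{-A}.
\]
Now $\int_0^TA\dd t\leq1$, $A\geq c_1(2T)^{-1/3}$, $m\leq1$, and $m=1$ on $J$. The theorem follows from \eqref{wq}, \eqref{diff} and Gronwall's lemma. \qed

\subsection{Proof of Theorem \ref{T1}}

Let $\chi\in C_c^\infty(I)$ be supported in a compact interval $J\subset I$. The equation gives
\begin{equation}\label{weak}
\Big|\int_I\big(y(T)-y(0)\big)\chi\Big|\leq C_\chi\int_0^T\big(\|y\|_{L^2(J)}+\|y\|_{L^2(J)}^2\big)\dd t .
\end{equation}
Suppose that the two end states have norm at most $R$ in $L^2(I)$. By Proposition \ref{apriori}, the right side of \eqref{weak} is then at most $C(\chi,R)T$ for all $T\leq\tau(J,R)$.

(1) Choose $\chi$ with $\int(y_1-y_0)\chi=1$, and let $R=1+\|y_0\|_{L^2(I)}+\|y_1\|_{L^2(I)}$. Take $\eta\leq1$ with $\eta\|\chi\|_{L^2}\leq\frac12$. If the inequality in (1) fails, the left side of \eqref{weak} is at least $\frac12$. This is impossible for small $T$.

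(2) The states $y_n(T_n)$ are bounded in $L^2(I)$. After passing to a subsequence, either $T_n\to0$ or $\inf T_n>0$. In the first case \eqref{weak} gives $\int(y_1-y_0)\chi=0$ for every $\chi$. In the second case normalize the potentials by $\inf_Ih_n(T_n,\cdot)=0$. The quantities $M$ of Theorem \ref{T3} are then bounded. So $y_n(T_n)$ is bounded in $C^j(J)$ for all $j$ and $J$, and $y_1\in C^\infty(I)$. Finally, the set of states which are smooth on $I$ or equal to $y_0$ on $I$ has empty interior.

(3) Choose $\chi$ with $\int\varphi\chi=1$, and let $\eps\|\varphi\|_{L^2(I)}\leq1$. We use \eqref{weak}, Proposition \ref{apriori} and Theorem \ref{T4}, with $z=0$ and $R=1$. For $T\leq\tau$ they give
\[
\eps\leq C_3T\big(\eps+e^{-cT^{-1/3}}\big),
\]
with constants independent of $\eps$. Thus either $T\geq\min\{\tau,1/(2C_3)\}$ or $\eps\leq e^{-cT^{-1/3}}$. For small $\eps$, both alternatives imply $T\geq c^3(\log(1/\eps))^{-3}$. \qed

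\section{The KS equation on a star-shaped tree}\label{S4}

In this section $\Gamma$ is the star, $\mu=0$, $\lambda>0$, $\lambda\notin\mathcal N$ and $T\leq1$.

\subsection{Well-posedness}

Let $\mathcal A=\partial_x^4+\lambda\partial_x^2$, with the vertex conditions of \eqref{star} for $f=0$. By \cite[Section 2]{CIP}, this operator is self-adjoint and bounded below, with compact resolvent. Its form domain is a closed subspace of $H^2(\Gamma)$. As in that paper, the boundary data are lifted by $(x/L)^4(x-L)f^i(t)$. Consider the linear system with controls $f\in H_0^1(0,T)^N$ and a source $F$. The energy estimate gives
\begin{equation}\label{lin}
\|y\|_{X_T}\leq C\big(\|y_0\|_{L^2(\Gamma)}+\|f\|_{H^1}+\|F\|_{L^1(0,T;L^2(\Gamma))}\big),
\end{equation}
with $C$ independent of $T\leq1$. Also $\|yz_x\|_{L^1(0,T;L^2(\Gamma))}\leq C\|y\|_{X_T}\|z\|_{X_T}$.

Let $y_{\rm lin}$ be the solution with $F=0$. If $\|y_{\rm lin}\|_{X_T}$ is below a constant independent of $T$, the contraction principle gives a solution of \eqref{star} with
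\begin{equation}\label{quad}
\|y\|_{X_T}\leq2\|y_{\rm lin}\|_{X_T},\qquad\|y-y_{\rm lin}\|_{X_T}\leq C\|y_{\rm lin}\|_{X_T}^2 .
\end{equation}

\subsection{Controllability problem}

We need the following three facts from \cite[Section 2]{CIP}.
\begin{enumerate}
\item[(i)] The distinct eigenvalues $\alpha_0<\alpha_1<\cdots$ of $\mathcal A$ satisfy $\alpha_n=(\frac{\pi}{2L})^4(n+n_*)^4+o(n^3)$ for some real $n_*$.
\item[(ii)] The eigenspace of $\alpha_n$ consists of the functions $(c_1\Psi_n,\dots,c_N\Psi_n)$, where $\|\Psi_n\|_{L^2(0,L)}=1$. Depending on $n$, the constraint on the coefficients is $c_1=\dots=c_N$ or $\sum c_i=0$. Since $\lambda\notin\mathcal N$, one has $\inf_n|\Psi_n''(L)|>0$.
\item[(iii)] One has $y_{\rm lin}(T)=0$ if and only if, for every eigenpair $(\alpha_n,\phi)$,
\[
\sum_{i=1}^N\phi_{xx}^i(L)\int_0^Tf^i(T-t)e^{-\alpha_nt}\dd t=e^{-\alpha_nT}(y_0,\phi)_{L^2(\Gamma)}.
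\]
\end{enumerate}
We solve this moment problem by the classical construction of biorthogonal functions \cite{FR,SAI}, keeping track of $T$.

\begin{lemma}\label{cost}
For every $y_0\in L^2(\Gamma)$ there is $f\in H_0^1(0,T)^N$, with $f^N\equiv0$, such that $y_{\rm lin}(T)=0$ and $\|f\|_{H^1}\leq e^{CT^{-1/3}}\|y_0\|_{L^2(\Gamma)}$.
\end{lemma}

\begin{proof}
By (ii), the map $\phi\mapsto(\phi_{xx}^i(L))_{i<N}$ is bounded below on each eigenspace, uniformly in $n$. Hence there are real numbers $c_{n,i}$, with $|c_{n,i}|\leq Ce^{-\alpha_nT}\|y_0\|_{L^2(\Gamma)}$, such that (iii) holds when $f^N\equiv0$ and
\begin{equation}\label{mom}
\int_0^Tf^i(T-t)e^{-\alpha_nt}\dd t=c_{n,i},\qquad n\geq0,\quad i<N .
\end{equation}

By (i), $|\alpha_m-\alpha_n|\geq c|m-n|^4$. Therefore the entire function
\[
\Pi_n(z)=\prod_{m\neq n}\Big(1-\frac{z-\alpha_n}{\alpha_m-\alpha_n}\Big)
\]
satisfies $|\Pi_n(z)|\leq\exp(C|z-\alpha_n|^{1/4})$. It equals $1$ at $\alpha_n$ and vanishes at the other eigenvalues.

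Fix a Gevrey function $g\geq0$, supported in $[0,1]$, with $\int g=1$ and $|\widehat g(\xi)|\leq Ce^{-c|\xi|^{1/2}}$. With $p=\lceil T^{-1/3}\rceil$, put
\[
G(z)=\Big(\int_0^1g(s)e^{-zTs/(2p)}\dd s\Big)^p .
\]
This is the Laplace transform of a probability density supported in $[0,T/2]$. Thus $G(\alpha_n)\geq ce^{-\alpha_nT/2}$. For real $\xi$ we have
\[
|G(\mathrm i\xi)|\leq\exp\big(CT^{-1/3}-cT^{1/3}|\xi|^{1/2}\big).
\]
By Young's inequality, $C|\xi|^{1/4}\leq\frac c2T^{1/3}|\xi|^{1/2}+C'T^{-1/3}$. The Paley--Wiener theorem now shows that $\Pi_nG/G(\alpha_n)$ is the Laplace transform of a real function $q_n\in C^\infty(\mathbb R)$, supported in $[0,T/2]$, with
\[
\|q_n\|_{H^1}\leq\exp\big(\alpha_nT/2+C|\alpha_n|^{1/4}+CT^{-1/3}\big).
\]
The functions $f^i(T-t)=\sum_nc_{n,i}q_n(t)$ solve \eqref{mom}. The bound on $f$ follows from
\[
\sum_n\exp\big(-\alpha_nT/2+C|\alpha_n|^{1/4}\big)\leq e^{C'T^{-1/3}}\sum_ne^{-\alpha_nT/4}\leq e^{C''T^{-1/3}}.\qedhere
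\]
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

The lower bound is Theorem \ref{T1}(3), applied on an edge where $\varphi\neq0$. For the upper bound we use the method of Liu, Takahashi and Tucsnak \cite{LTT}, in the form of a time iteration as in \cite{Mar}.

Split $[0,T)$ into consecutive intervals of lengths $T_j=2^{-j}T$, $j\geq1$. On each of them we use the control of Lemma \ref{cost} for the current state. Let $a_j$ be the norm of this state, and put $K_j=\exp(C_4T_j^{-1/3})$. By \eqref{lin} and \eqref{quad}, we can fix $C_4$ so large that the following holds. If $K_ja_j\leq1$, the nonlinear solution exists on the $j$-th interval, its norm and that of the control are at most $K_ja_j$, and
\[
a_{j+1}\leq(K_ja_j)^2 .
\]
Since $3\cdot2^{1/3}<4$, the inequality $a_j\leq K_j^{-3}$ implies $a_{j+1}\leq K_j^{-4}\leq K_{j+1}^{-3}$.

Suppose that $a_1\leq K_1^{-3}$. The norms of the pieces are then at most $K_j^{-2}$, which is summable. So the pieces join into a control $f\in H_0^1(0,T)^N$ and a solution $y\in X_T$ with $y(T)=0$. For $y_0=\eps\varphi$ and small $\eps$, the condition $a_1\leq K_1^{-3}$ holds with $T=C(\log(1/\eps))^{-3}$. \qed

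\section{Further control results}\label{S5}

Theorem \ref{T3} also restricts what can be done in large time, uniformly in the initial state. The second statement below is a counterpart for \eqref{KS} of the large-time obstruction of \cite{GI}. It shows that even polynomial targets can be out of reach.

\begin{corollary}
Let $J=[x_c-\ell,x_c+\ell]\subset I$, with $\ell>0$. There are $c,C>0$, depending only on $\lambda,\mu,I,J$, such that every local solution with $T\geq1$ has the following properties.
\begin{enumerate}
\item If $y(T)=0$ on $I$, then $|y|\leq C$ on $[T-c,T]\times J$.
\item If $A>C$, then $\|y(T)-A(\cdot-x_c)\|_{L^1(I)}>1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem \ref{T3} with $h(T,\cdot)=0$, so that $M\leq2$. For (2), suppose that the norm is at most $1$, and normalize the potential by $h(T,x_c)=1$. Then $h(T,x)\geq A(x-x_c)^2/2\geq0$ on $I$, and $M\leq3$. Theorem \ref{T3} bounds $A\ell^2/2$ by a constant.
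\end{proof}

\begin{thebibliography}{99}

\bibitem{CIP} C. M. Cazacu, L. I. Ignat and A. F. Pazoto, \emph{Null-controllability of the linear Kuramoto--Sivashinsky equation on star-shaped trees}, SIAM J. Control Optim. \textbf{56} (2018); arXiv:1611.04111.

\bibitem{Cer} E. Cerpa, \emph{Null controllability and stabilization of the linear Kuramoto--Sivashinsky equation}, Commun. Pure Appl. Anal. \textbf{9} (2010), 91--102.

\bibitem{CGM} E. Cerpa, P. Guzm\'an and A. Mercado, \emph{On the control of the linear Kuramoto--Sivashinsky equation}, ESAIM Control Optim. Calc. Var. \textbf{23} (2017), 165--194.

\bibitem{CM} E. Cerpa and A. Mercado, \emph{Local exact controllability to the trajectories of the 1-D Kuramoto--Sivashinsky equation}, J. Differential Equations \textbf{250} (2011), 2024--2044.

\bibitem{Cha} M. Chapouly, \emph{Global controllability of nonviscous and viscous Burgers-type equations}, SIAM J. Control Optim. \textbf{48} (2009), 1567--1599.

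\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. \textbf{62} (2004), 687--700.

\bibitem{Eid} S. D. Eidelman, \emph{Parabolic systems}, North-Holland, Amsterdam, 1969.

\bibitem{FR} H. O. Fattorini and D. L. Russell, \emph{Exact controllability theorems for linear parabolic equations in one space dimension}, Arch. Rational Mech. Anal. \textbf{43} (1971), 272--292.

\bibitem{FG} E. Fern\'andez-Cara and S. Guerrero, \emph{Remarks on the null controllability of the Burgers equation}, C. R. Math. Acad. Sci. Paris \textbf{341} (2005), 229--232.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Gao1} P. Gao, \emph{Global exact controllability to the trajectories of the Kuramoto--Sivashinsky equation}, Evol. Equ. Control Theory \textbf{9} (2020).

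\bibitem{Gao2} P. Gao, \emph{Irreducibility of Kuramoto--Sivashinsky equation driven by degenerate noise}, ESAIM Control Optim. Calc. Var. \textbf{28} (2022), article 20.

\bibitem{GO} L. Giacomelli and F. Otto, \emph{New bounds for the Kuramoto--Sivashinsky equation}, Comm. Pure Appl. Math. \textbf{58} (2005), 297--318.

\bibitem{GI} S. Guerrero and O. Yu. Imanuvilov, \emph{Remarks on global controllability for the Burgers equation with two control forces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{24} (2007), 897--906.

\bibitem{HM} V. Hern\'andez-Santamar\'ia and S. Majumdar, \emph{On the controllability of the Kuramoto--Sivashinsky equation on multi-dimensional cylindrical domains}, arXiv:2508.00812.

\bibitem{KT} Y. Kuramoto and T. Tsuzuki, \emph{Persistent propagation of concentration waves in dissipative media far from thermal equilibrium}, Progr. Theoret. Phys. \textbf{55} (1976), 356--369.

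\bibitem{LTT} Y. Liu, T. Takahashi and M. Tucsnak, \emph{Single input controllability of a simplified fluid-structure interaction model}, ESAIM Control Optim. Calc. Var. \textbf{19} (2013), 20--42.

\bibitem{MM} S. Majumdar and D. Mondal, \emph{Small-time global controllability of a class of bilinear fourth-order parabolic equations}, arXiv:2512.23339.

\bibitem{Mar} F. Marbach, \emph{Time-iteration methods for controllability}, arXiv:2602.19272.

\bibitem{Pan} E. Yu. Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes \textbf{55} (1994), 517--525.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{SAI} T. I. Seidman, S. A. Avdonin and S. A. Ivanov, \emph{The ``window problem'' for series of complex exponentials}, J. Fourier Anal. Appl. \textbf{6} (2000), 233--254.

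\bibitem{Siv} G. I. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames, I}, Acta Astronaut. \textbf{4} (1977), 1177--1206.

\bibitem{Tak} T. Takahashi, \emph{Boundary local null-controllability of the Kuramoto--Sivashinsky equation}, Math. Control Signals Systems \textbf{29} (2017).

\end{thebibliography}
\end{document}
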